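\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\bbR}{\mathbb R}\newcommand{\bbC}{\mathbb C}\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbT}{\mathbb T}\newcommand{\bbE}{\mathbb E}
\newcommand{\sE}{\mathsf E}\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\la}{\lambda}\newcommand{\om}{\omega}\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}\newcommand{\pd}{\partial}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Jacobi inversion and almost periodicity\\ beyond Widom domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
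\maketitle

\begin{abstract}
We solve the Jacobi inversion problem, for almost every character, in the complement of an arbitrary uniformly perfect subset of the real line. Neither the Widom condition nor the Direct Cauchy Theorem is assumed, and the set may have zero length. As an application we construct the isospectral torus of such a set, for instance of the middle-thirds Cantor set. It consists of Besicovitch almost periodic Jacobi matrices and is the mean square limit of the finite gap tori. If the Widom condition fails, its parametrization by characters is discontinuous.
\end{abstract}

\section{Introduction}

The Fourier series of \cite{SY} and the Fourier integral of \cite{Y} rest on the same fact: in a Widom domain with the Direct Cauchy Theorem (DCT), the Abel map identifies divisors with characters. We show that this identification survives, almost everywhere, far outside the Widom class.

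Let $\sE$ be a compact set with infinitely many gaps,
\begin{equation}\label{set}
\sE=[0,1]\setminus\bigcup_{j\ge1}(a_j,b_j),\qquad \ell_j=b_j-a_j,
\end{equation}
such that $\Omega=\overline{\bbC}\setminus\sE$ is regular for the Dirichlet problem. Let $G(z,z_0)$ be the Green function, $G(z)=G(z,\infty)$, and let $\om_k(z)$ be the harmonic measure of $\sE\cap[b_k,1]$. We put
$$
h_j=\max_{[a_j,b_j]}G,\qquad \eta_k=\om_k(\infty).
$$
The domain is of \emph{Widom type} if $\sum h_j<\infty$. A character of $\pi_1(\Omega)$ is determined by its values on loops around the sets $\sE\cap[b_k,1]$. So the group of characters is $\bbT=(\bbR/\bbZ)^{\mathbb N}$, with Haar measure $d\al$.

A \emph{divisor} is a sequence $D=\{(\la_j,\ep_j)\}$ with $\la_j\in[a_j,b_j]$ and $\ep_j=\pm1$, where the sign is disregarded at the ends of the gap. Divisors form a product of circles $\cD(\sE)$. The \emph{Abel map} is the series
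\begin{equation}\label{abel}
\cA_k(D)=\frac12\sum_{j\ge1}\ep_j\bigl(\om_k(\la_j)-\om_k(a_j)\bigr)\mod 1 .
\end{equation}
It converges absolutely for all $D$ precisely in the Widom case.

The canonical product
\begin{equation}\label{r}
r(z,D)=-\frac1{\sqrt{z(z-1)}}\prod_{j\ge1}\frac{z-\la_j}{\sqrt{(z-a_j)(z-b_j)}}=\int\frac{d\sigma_D(\la)}{\la-z}
\end{equation}
converges for every $D$ and defines a probability measure $\sigma_D$ on $\sE$. Suppose that all $\la_j$ lie in the open gaps. Put $w_j=1/r'(\la_j)>0$, $q_0=\int\la\,d\sigma_D$, and
\begin{equation}\label{m}
m_\pm(z)=\frac12\Bigl(-\frac1{r(z)}-z+q_0\Bigr)\pm\frac12\sum_j\frac{\ep_jw_j}{\la_j-z}.
\end{equation}
These are Stieltjes transforms of positive measures, and $\sum w_j\le1$. If both signs occur infinitely often, these measures have infinite supports. Then there is a unique two-sided Jacobi matrix $J(D)$,
$$
(Ju)_n=p_nu_{n-1}+q_nu_n+p_{n+1}u_{n+1},\qquad p_n>0,
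$$
with this $q_0$ and with $p_1^2r_+=m_+$, $p_0^2r_-=m_-$. Here $r_\pm$ are the resolvent functions of the restrictions of $J$ to $\pm n\ge1$. The diagonal resolvent entry of $J(D)$ at the site $0$ is $r(z,D)$. A Jacobi matrix is \emph{reflectionless} on $\sE$ if all its diagonal resolvent entries have pure imaginary boundary values a.e.\ on $\sE$.

\begin{theorem}[see \cite{SY}]
Let $\Omega$ be of Widom type with DCT. Then $\cA:\cD(\sE)\to\bbT$ is a homeomorphism. The reflectionless matrices with spectrum $\sE$ have the form $p_n=p(\al-n\eta)$, $q_n=q(\al-n\eta)$, $\al\in\bbT$, with continuous functions $p,q$.
\end{theorem}

Volberg and Yuditskii \cite{VY} studied Widom domains without DCT. Under an absolute continuity assumption they showed that almost every character still has a single preimage, although almost periodicity in the sense of Bohr may be lost. See also the recent paper \cite{DLS} on the almost periodicity properties arising from this theory.

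A Widom set has positive length, so none of this applies to the classical Cantor set. For sets of zero length, almost periodic matrices are known for certain polynomial Julia sets \cite{BBM,PVY}, where an exact renormalization is available. Stationary random matrices with a prescribed density of states were constructed in \cite{CK}, but that result gives no parametrization by characters. Mantica \cite{M1} and Kr\"uger and Simon \cite{KS} conjectured almost periodic behavior for the recurrence coefficients of self-similar measures. The question of what the isospectral torus of a Cantor set should be is discussed in \cite{KS} and studied numerically in \cite{M2}. We answer it for the following class.

\begin{definition}
$\sE$ is \emph{uniformly perfect} if there is $\kappa>0$ such that for all $t\in\sE$ and $0<y\le\operatorname{diam}\sE$ some $t'\in\sE$ satisfies $\kappa y\le|t-t'|\le y$.
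\end{definition}

Homogeneous sets and self-similar Cantor sets are uniformly perfect. \emph{From now on $\sE$ is uniformly perfect.} The domain $\Omega$ is then regular.

\begin{proposition}\label{pnu}
There is a probability measure $\nu$ on $\cD(\sE)$ with the following properties. The $\ep_j$ are independent symmetric signs, independent of $\{\la_j\}$. For every $M$, the vector $(\la_1,\dots,\la_M)$ has the density
\begin{equation}\label{det}
\det\bigl[\om_k'(\la_j)\bigr]_{j,k=1}^M,
\end{equation}
which is positive a.e.\ on $\prod_{j\le M}(a_j,b_j)$.
\end{proposition}

Let $\sE_N=[0,1]\setminus\bigcup_{j\le N}(a_j,b_j)$. A superscript $N$ refers to this set. In particular, $D^N(\al)$ and $J^N(\al)$ are the finite gap divisor and matrix with the character $(\al_1,\dots,\al_N)$. Our main result is the following theorem.

\begin{theorem}\label{t1}
The series \eqref{abel} converges $\nu$-a.e., and
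$$
\cA:(\cD(\sE),\nu)\to(\bbT,d\al)
$$
is an isomorphism of measure spaces. Its inverse $D(\al)$ is the coordinatewise limit in measure of $D^N(\al)$.
\end{theorem}

A sequence is \emph{Besicovitch almost periodic} if it can be approximated by trigonometric polynomials in the seminorm $\limsup_{n\to\infty}\bigl(\frac1{2n}\sum_{|k|\le n}|u_k|^2\bigr)^{1/2}$. The definition for functions on $\bbR$ is analogous.

\begin{theorem}\label{t2}
The matrices $J(\al)=J(D(\al))$ have the following properties.
\begin{itemize}
\item[(a)] There are $p,q\in L^\infty(\bbT)$ such that
$$
p_n(\al)=p(\al-n\eta),\qquad q_n(\al)=q(\al-n\eta).
$$
The coefficients of $J^N(\al)$ converge to these in $L^2(d\al)$. For a.e.\ $\al$ both sequences are Besicovitch almost periodic, with frequencies in the group generated by the $\eta_k$.
\item[(b)] For a.e.\ $\al$, the spectrum of $J(\al)$ is $\sE$, and $J(\al)$ is reflectionless on $\sE$.
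\item[(c)] The mean of $\sigma_{D(\al)}$ is the equilibrium measure of $\sE$. For some $\delta=\delta(\kappa)>0$,
$$
\int_\bbT\iint|s-t|^{-\delta/2}\,d\sigma_{D(\al)}(s)\,d\sigma_{D(\al)}(t)\,d\al<\infty .
$$
In particular, if $|\sE|=0$, then a.e.\ $J(\al)$ has purely singular continuous spectrum.
\item[(d)] Fix $z\notin\bbR$. The series in
$$
V(z,\al)=|r(z,D(\al))|^{1/2}\exp\Bigl(-\frac12\sum_j\ep_jG(z,\la_j)\Bigr),\qquad W(\al)=\frac12\sum_j\ep_jG(\la_j)
$$
converge a.e. The solution of $J(\al)u=zu$ that is square summable at $+\infty$, and the coefficients, satisfy for a.e.\ $\al$
\begin{equation}\label{weyl}
\Bigl|\frac{u_n}{u_0}\Bigr|=e^{-nG(z)}\frac{V(z,\al-n\eta)}{V(z,\al)},\qquad
\frac{p_1\cdots p_n}{(\operatorname{cap}\sE)^n}=e^{W(\al)-W(\al-n\eta)} .
\end{equation}
\end{itemize}
\end{theorem}

Thus the canonical products of \cite{SY,Y} keep their meaning when the Blaschke condition fails, as conditionally convergent products. What is lost is continuity.

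\begin{theorem}\label{t3}
If $\sum h_j=\infty$, then $p$ and $q$ cannot both coincide a.e.\ with continuous functions. If moreover $1,\eta_1,\eta_2,\dots$ are rationally independent, then a.e.\ $J(\al)$ is not almost periodic in the sense of Bohr.
\end{theorem}

The map $\cA$ and the measure $\nu$ are defined through harmonic measures. Hence Theorem \ref{t1} passes to unbounded sets $\mathsf S\subset\bbR_+$, as in \cite{Y}, by the substitution $\la\mapsto\la/(\la+1)$. For Widom sets with DCT, almost periodic KdV solutions were constructed in \cite{EVY}. Outside this class we obtain the following statement.

\begin{corollary}\label{ckdv}
Let $\mathsf S=\bbR_+\setminus\bigcup(a_j,b_j)$ contain $[1,\infty)$, and let $\mathsf S\cap[0,2]$ be uniformly perfect. Put $U(\al)=\sum_j(a_j+b_j-2\la_j(\al))$. There are $\xi,\zeta\in\bbR^{\mathbb N}$ such that, for a.e.\ $\al$, the function $U(\al-x\xi-t\zeta)$ agrees a.e.\ with a smooth bounded solution of $u_t=6uu_x-u_{xxx}$. The potential $u(\cdot,0)$ is reflectionless with spectrum $\mathsf S$. Both $u(\cdot,0)$ and $u(0,\cdot)$ are Besicovitch almost periodic.
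\end{corollary}

\begin{remark}
Theorem \ref{t2} concerns almost every character. It does not decide the conjectures of \cite{M1,KS} for a particular measure, such as the Cantor measure.
\end{remark}

\begin{remark}
Convergence of \eqref{abel} is the easy part: the signs are random, and $\sum h_j^2<\infty$. The difficulty is to show that the character determines the divisor. No Hardy spaces are available for this. Instead we bound the derivatives of $D^N(\al)$ in $\al$, in the mean and uniformly in $N$. The bound comes from an exact formula for second moments and a decay estimate, Lemma \ref{main}.
\end{remark}

\section{Finite gap approximation}

All the sets $\sE_N$, including $\sE_\infty=\sE$, are uniformly perfect with the constant $\kappa/4$. Indeed, a point of $\sE_N$ either lies within $\kappa y/4$ of $\sE$ or is the center of a subinterval of $\sE_N$ of that radius.

A uniformly perfect set satisfies the capacity density condition \cite{Po}. This gives the following standard estimate, see e.g.\ \cite{An}. There are $C$ and $\beta\in(0,1]$, depending only on $\kappa$, such that
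\begin{equation}\label{holder}
u(z)\le C\bigl(|z-t|/y\bigr)^\beta\sup u
\end{equation}
whenever $t\in\sE_N$, $y\le1$, and $u\ge0$ is continuous and subharmonic in the disk $|z-t|<y$ and vanishes on $\sE_N$. Below, constants never depend on $N$.

\begin{lemma}\label{lpot}
\begin{itemize}
\item[(a)] $\sum h_j\ell_j^\varepsilon<\infty$ for every $\varepsilon>0$, and $\sum h_j^2<\infty$.
\item[(b)] Let $k\le N\le\infty$, $j\ne k$, $\la\in[a_j,b_j]$. Then $|\om_k^N(\la)-\om^N_k(a_j)|\le C_kG(\la)$. For $N=\infty$ the reverse inequality holds with a constant $c_k>0$. Also $G^N\le G$, and $G^N(z,\la)\le C_zG(\la)$ for $z\notin\bbR$, $\la\in[0,1]$.
\item[(c)] $\om_k^N\to\om_k$, $G^N\to G$ and $G^N(z,\cdot)\to G(z,\cdot)$ uniformly.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By \eqref{holder}, $G(z)\le C\operatorname{dist}(z,\sE)^\beta$ near $\sE$. So $h_j\le C\ell_j^\beta$, and the second claim follows from the first.

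Consider the gaps with $y/2<\ell_j\le y$, where $y\le1$. There are at most $2/y$ of them. Write $G=\int\log|z-s|\,d\om(s)-\log\operatorname{cap}\sE$, where $\om$ is the equilibrium measure. This function increases with $|\operatorname{Im}z|$, so Harnack's inequality gives $h_j\le CG(a_j+iy)$. With $y'=y^{1/\beta}$ we have
$$
G(a_j+iy)\le Cy+\frac12\int\log\frac{y^2+(a_j-s)^2}{y'^2+(a_j-s)^2}\,d\om(s).
$$
The points $a_j$ are $y/2$-separated. Hence the sum of $h_j$ over these gaps is at most $C(1+\log\frac1y)$. It remains to sum over dyadic $y$.

(b) Take a circle that passes through the midpoint of $(a_k,b_k)$ and surrounds $[0,a_k]$. On it, $G$ and $\om_k$ are bounded above and below, and $\om_k^N\le1$. The maximum principle gives the claims for the gaps to the left of $a_k$. For the other gaps use $1-\om^N_k$. The Green functions are treated in the same way.

(c) Each difference is a bounded harmonic function off $\sE_N$. By (b), its boundary values are $O(\sup_{j>N}h_j)$.
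\end{proof}

We use the following classical facts for $N<\infty$, see \cite{SY} and \cite[Chapters 8, 9]{Te}.

Formulas \eqref{r} and \eqref{m} parametrize the reflectionless matrices with spectrum $\sE_N$ by $\cD(\sE_N)$. The map $\cA^N$ is a diffeomorphism of $N$-dimensional tori. The shift $(p_n,q_n)\mapsto(p_{n+1},q_{n+1})$ corresponds to $\al\mapsto\al-\eta^N$, and \eqref{weyl} holds. (For $n=1$, the logarithms of the two sides of the first formula have the same singularities, and they agree on $\sE_N$ by the reflectionless property. The second formula is the limit $z\to\infty$.)

Finally, put
$$
R(z)=z(z-1)\prod_{j\le N}(z-a_j)(z-b_j),\qquad P(z)=\prod_{j\le N}(z-\la_j),
$$
so that $r=-P/\sqrt R$. The functions $2\pd_z\om_k^N$ form a basis of the space $\{O/\sqrt R:\deg O\le N-1\}$. On the gaps they equal $(\om_k^N)'$, and $\int_{a_j}^{b_j}(\om_k^N)'=\delta_{jk}$.

\begin{proof}[Proof of Proposition \ref{pnu}]
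Let $\nu^N$ be the pull-back of the Haar measure under $\cA^N$. The Jacobian of $\cA^N$ has modulus $2^{-N}|\det[(\om^N_k)'(\la_j)]|$, which does not depend on the signs. The determinant has integral $1$ over $\prod(a_j,b_j)$, and it has a constant sign by the Vandermonde formula. So under $\nu^N$ the signs are independent and symmetric, and the points have the density
\begin{equation}\label{vdm}
\det\bigl[(\om^N_k)'(\la_j)\bigr]_{j,k=1}^N=\frac1Z\prod_{i<j}|\la_i-\la_j|\prod_j|R(\la_j)|^{-1/2}.
\end{equation}
Integrating out $\la_{M+1},\dots,\la_N$ leaves the principal minor of order $M$. As $N\to\infty$, this minor tends to \eqref{det} locally uniformly in the open gaps.

The distribution function of $\la_j$ is $\om_j^N$, and it converges uniformly to the continuous function $\om_j$. Hence no mass escapes to the ends of the gaps. Therefore
\begin{equation}\label{tv}
\text{the marginals of $\nu^N$ on the first $M$ circles converge in total variation.}
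\end{equation}
The limits are consistent and define $\nu$. The density \eqref{det} is real analytic, nonnegative and not identically zero, so it is positive a.e.
\end{proof}

We write $\bbE$ for the mean with respect to $\nu^N$, and $\nu^\infty=\nu$. If $|c_j(\la)|\le Ch_j$ for $j>M$, then independence of the signs gives
\begin{equation}\label{tail}
\bbE\Bigl|\sum_{M<j\le N}\ep_jc_j(\la_j)\Bigr|^2\le C^2\sum_{j>M}h_j^2 .
\end{equation}
For $N=\infty$ such a series converges a.e., by the Rademacher theorem. In view of Lemma \ref{lpot}, this applies to \eqref{abel} and to the series in Theorem \ref{t2}(d).

\section{Moments of the resolvent function}

In this section $N<\infty$. Averaging over a finite gap torus by means of \eqref{vdm} goes back at least to \cite{FFM}. The pair of polynomials below is the one used in the Whitham theory, see also \cite{DLVY}.

Let $\mathcal Q$ be the space of polynomials $Q$ of degree at most $N+1$ such that $\int_{a_j}^{b_j}Q/\sqrt R\,d\la=0$ for all $j\le N$. A real element of $\mathcal Q$ has a zero in every gap. Therefore $\mathcal Q$ is spanned by two real monic polynomials $Q_1$ and $Q_2$, of degrees $N$ and $N+1$. Moreover $g:=Q_1/\sqrt R=2\pd_zG^N$.

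\begin{lemma}\label{lmom}
We have $\bbE P(z)=Q_1(z)$ and
\begin{equation}\label{two}
\bbE P(z)P(w)=\frac{Q_2(z)Q_1(w)-Q_1(z)Q_2(w)}{z-w}.
\end{equation}
\end{lemma}

\begin{proof}
The product of $(z-w)P(z)P(w)$ and the Vandermonde determinant of $\la_1,\dots,\la_N$ is the Vandermonde determinant of $\la_1,\dots,\la_N,w,z$. It is antisymmetric in $z$ and $\la_j$. So its integral vanishes when both of these variables run over the $j$-th gap with the weight $|R|^{-1/2}$. Thus $(z-w)\bbE P(z)P(w)$ belongs to $\mathcal Q$ as a function of $z$.

In the same way $\bbE P\in\mathcal Q$, whence $\bbE P=Q_1$. The first polynomial therefore has the leading coefficient $Q_1(w)$. It vanishes at $z=w$, and \eqref{two} follows.
\end{proof}

For $t\in\sE_N$ we have $Q_1(t)\ne0$, and we put
$$
P_t(z)=\frac{\bbE P(z)P(t)}{Q_1(t)},\qquad r_t=-\frac{P_t}{\sqrt R},\qquad f_t(z)=-(z-t)r_t(z).
$$
By \eqref{two}, $(z-t)P_t=Q_2-cQ_1$ with a real constant $c$. This has two consequences.

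First, $P_t$ is monic and has one zero in each gap. So $r_t$ is the Stieltjes transform of a probability measure $\rho_t$ on $\sE_N$.

Second, $f_t$ is pure imaginary on the bands and has zero integrals over the gaps. So $\operatorname{Re}\int_0^zf_t$ is continuous in $\bbC$, even in $\operatorname{Im}z$, harmonic off $\sE_N$, and zero on $\sE_N$.

\begin{lemma}[Main lemma]\label{main}
There is $\delta=\delta(\kappa)\in(0,1)$ such that
$$
\rho_t([t-y,t+y])\le2y^\delta,\qquad t\in\sE_N,\quad y>0.
$$
\end{lemma}

\begin{proof}
We will show that
\begin{equation}\label{diff}
y\,\pd_y\log|f_t(t+iy)|\ge\delta,\qquad 0<y\le1 .
\end{equation}
Since $|f_t(t+i)|\le1$, this gives $|f_t(t+iy)|\le y^\delta$. The claim then follows from $\rho_t([t-y,t+y])\le2y\operatorname{Im}r_t(t+iy)$.

Fix $t,y$ and put $f(z)=f_t(t+yz)/|f_t(t+iy)|$. Then $f(z)=-zH(z)$, where $H$ has positive imaginary part in $\bbC_+$ and $|H(i)|=1$. Comparing the exponential representations of $H$ and of $-1/z$, we get
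$$
\log f(z)=\int_\bbR\Bigl(\frac1{s-z}-\frac s{1+s^2}\Bigr)\varphi(s)\,ds,\qquad |\varphi|\le1,\quad s\varphi(s)\le0 .
$$
Differentiation along the imaginary axis shows that the left hand side of \eqref{diff} equals
\begin{equation}\label{pos}
\int_\bbR\frac{2|s|\,|\varphi(s)|}{(1+s^2)^2}\,ds .
\end{equation}

Assume that no $\delta$ works. Then there is a sequence of finite gap sets with the constant $\kappa/4$, and of points $t$ and scales $y$, along which \eqref{pos} tends to zero. Let $f_n$, $\varphi_n$ be the corresponding functions, and let $\mathsf F_n$ be the rescaled sets. Each $\mathsf F_n$ contains $0$ and a point $t_n$ with $\kappa/4\le|t_n|\le1$.

We have $\varphi_n\to0$ in measure on bounded intervals. By dominated convergence, $f_n\to1$ locally uniformly in $\bbC_+$. The usual bound for $H$ gives $|f_n(z)|\le C/\operatorname{Im}z$ on bounded subsets of $\bbC_+$.

Let $v_n=\operatorname{Re}\int_0^zf_n$, extended evenly to the lower half plane, and let $C_n=v_n(i)$. Then $v_n-C_n\to\operatorname{Re}z$ off the real axis, and
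$$
|v_n(z)-C_n|\le C\bigl(1+\log^+(1/|\operatorname{Im}z|)\bigr),\qquad |z|\le3 .
$$
Pass to a subsequence along which $t_n\to t_*\ne0$ and
$$
\frac{v_n(z)}{1+|C_n|}\to A+B\operatorname{Re}z,\qquad z\notin\bbR,\qquad |A|+B=1 .
$$
The functions $|v_n|/(1+|C_n|)$ vanish on $\mathsf F_n$ and are subharmonic. They are bounded in $L^1(|z|<3)$, and hence uniformly bounded for $|z|\le2$. Apply \eqref{holder} to them at the points $0$ and $t_n$, and pass to the limit. We get $A=0$ and $A+Bt_*=0$, which contradicts $|A|+B=1$.
\end{proof}

\begin{lemma}\label{lest}
For $k\le N$,
\begin{gather}
\bbE\Bigl(\int_{a_k}^{b_k}|r(\la)|\,d\la\Bigr)^2\le Ch_k\ell_k^\delta,\label{e1}\\
\bbE\iint|s-t|^{-\delta/2}\,d\sigma_D(s)\,d\sigma_D(t)\le C,\label{e2}\\
\bbE w_k\le C\ell_k.\label{e3}
\end{gather}
\end{lemma}

\begin{proof}
Let $\la\in(a_k,b_k)$, let $t$ be the nearest end of this gap, and put $d=|\la-t|$. In \eqref{two} we may replace $Q_2$ by $(z-t)P_t$. Letting $z,w\to\la$, we obtain
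$$
\bbE\,r(\la)^2=f_t'(\la)g(\la)-f_t(\la)g'(\la).
$$
For $|z-\la|\le d/2$, Lemma \ref{main} gives
$$
|r_t(z)|\le C\int\frac{d\rho_t(s)}{d+|s-t|}\le Cd^{\delta-1}.
$$
Hence $|f_t(\la)|\le Cd^\delta$ and $|f_t'(\la)|\le Cd^{\delta-1}$. The function $G^N$ is positive and harmonic in the disk $|z-\la|<d$, so $|g(\la)|\le Ch_k/d$ and $|g'(\la)|\le Ch_k/d^2$. Thus $\bbE\,r(\la)^2\le Ch_kd^{\delta-2}$, and Minkowski's inequality gives \eqref{e1}.

The measure $\sigma_D$ has the density $|P|/(\pi\sqrt{|R|})$ on $\sE_N$. In the interior of a band the sign of $P$ does not depend on $D$. Therefore $\bbE|P(s)P(t)|=|Q_1(t)P_t(s)|$, that is,
$$
\bbE\,[d\sigma_D(s)\,d\sigma_D(t)]=d\rho_t(s)\,d\om^N(t),
$$
where $\om^N$ is the equilibrium measure of $\sE_N$. Now \eqref{e2} follows from Lemma \ref{main}.

Finally, $w_k=\sqrt{|R(\la_k)|}/|P'(\la_k)|$. Multiplication by $w_k$ removes from \eqref{vdm} all the factors containing $\la_k$. So $\bbE w_k=\ell_kZ_k/Z$, where $Z_k$ is the integral of the remaining factors over the other variables. On the other hand, integrating \eqref{vdm} over the other variables gives $(\om_k^N)'(\la_k)$. This shows that $2\pd_z\om_k^N=O/\sqrt R$ with a polynomial $O$ whose leading coefficient is $\pm Z_k/Z$. Thus $2\pd_z\om^N_k\sim\pm(Z_k/Z)z^{-2}$ at infinity. Since $\om_k^N$ is harmonic and lies between $0$ and $1$ for $|z|>1$, we get $Z_k/Z\le C$.
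\end{proof}

\section{Jacobi inversion}

Fix $i$. Let $\phi(\la,\ep)$ be a smooth real function with compact support in $(a_i,b_i)\times\{\pm1\}$. We regard $\phi$ as a function of the divisor, and for $N\ge i$ we put $F^N(\al)=\phi(D^N(\al))$. This is a smooth function of $\al_1,\dots,\al_N$.

\begin{lemma}\label{lcomp}
The sequence $\{F^N\}$ is precompact in $L^2(\bbT)$.
\end{lemma}

\begin{proof}
Put
$$
A_{ik}=\int_{a_k}^{b_k}\frac{r(\la)}{\la-\la_i}\,d\la .
$$
The function $r(\la)/(\la-\la_i)$ has the form $O/\sqrt R$ with $\deg O=N-1$. Comparing the integrals over the gaps, we see that it equals $\sum_kA_{ik}(\om_k^N)'(\la)$. Evaluating at $\la=\la_j$ gives
$$
\sum_kA_{ik}(\om^N_k)'(\la_j)=\delta_{ij}/w_i .
$$
Since $\pd\al_k/\pd\la_j=\frac12\ep_j(\om^N_k)'(\la_j)$, this inverts the Jacobian matrix of the Abel map:
$$
\frac{\pd\la_i}{\pd\al_k}=2\ep_iw_iA_{ik}\qquad\text{for a.e. }\al .
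$$
Here $w_i\le1$. On the support of $\phi$, the point $\la_i$ stays at a positive distance from the other gaps. Hence $|A_{ik}|\le C_\phi\int_{a_k}^{b_k}|r|$ for $k\ne i$. Near this support $|r'|\le C_\phi$, so also $|A_{ii}|\le C_\phi(1+\int_{a_i}^{b_i}|r|)$. By \eqref{e1},
\begin{equation}\label{sob}
\|\pd_{\al_k}F^N\|_2^2\le C_\phi\,h_k\ell_k^\delta\qquad\text{for all }k\text{ and }N.
\end{equation}

Expand $F^N$ in the characters $e^{2\pi i\,m\cdot\al}$, where $m$ runs over the finitely supported integer sequences. Let $\Lambda$ be the finite set of those $m$ with $m_k=0$ for $k>M$ and $|m_k|\le L$ for $k\le M$. By Parseval's identity and \eqref{sob},
$$
\sum_{m\notin\Lambda}|\widehat{F^N}(m)|^2\le C_\phi\Bigl(\sum_{k>M}h_k\ell_k^\delta+\frac1{L^2}\sum_{k\le M}h_k\ell_k^\delta\Bigr).
$$
By Lemma \ref{lpot}(a), the right hand side is small for large $M$ and $L$. It does not depend on $N$.
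\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Convergence of \eqref{abel} was noted after \eqref{tail}. We claim that for every $m$, and for every bounded Borel function $\psi$ of finitely many coordinates of $D$,
\begin{equation}\label{joint}
\int\psi\,e^{-2\pi i\,m\cdot\cA^N}d\nu^N\to\int\psi\,e^{-2\pi i\,m\cdot\cA}\,d\nu .
\end{equation}
Indeed, cut the Abel series at $j=M$. By \eqref{tail} and Lemma \ref{lpot}(b), the error is small for large $M$, uniformly in $N\le\infty$. For the truncated series, \eqref{joint} follows from \eqref{tv} and Lemma \ref{lpot}(c).

The choice $\psi=1$ shows that $\cA$ carries $\nu$ to the Haar measure. The choice $\psi=\phi$ shows that all Fourier coefficients of $F^N$ converge. By Lemma \ref{lcomp}, $F^N$ converges in $L^2(\bbT)$ to some $F$. Moreover, \eqref{joint} says that $F\circ\cA$ is the conditional expectation of $\phi$ given $\cA$. But by \eqref{tv},
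$$
\int|F\circ\cA|^2d\nu=\lim\|F^N\|_2^2=\lim\int|\phi|^2d\nu^N=\int|\phi|^2d\nu .
$$
An orthogonal projection that preserves the norm of a vector fixes that vector. Hence $\phi(D)=F(\cA(D))$ for $\nu$-a.e.\ $D$.

For a.e.\ $D$ all $\la_j$ lie in the open gaps, and countably many functions $\phi$ separate such divisors. So $\cA$ is injective on a set of full measure, and it is an isomorphism. We have also shown that $\phi(D^N(\al))\to\phi(D(\al))$ in $L^2$ for every $\phi$. This gives the convergence in measure.
\end{proof}

\section{Jacobi matrices and Weyl solutions}

\begin{proof}[Proof of Theorem \ref{t2}]
For $\nu$-a.e.\ $D$, the $\la_j$ lie in the open gaps and both signs occur infinitely often. So $J(\al)$ is defined a.e.

(a) Since $\sum\ell_j\le1$, the tails of the products \eqref{r} tend to $1$, uniformly in $D$ and $N$, on compact subsets of $\bbC\setminus\sE$. By Theorem \ref{t1}, we have $r^N\to r$ locally uniformly, $q_0^N\to q_0$ and $w_j^N\to w_j$, all in measure. By \eqref{e3},
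$$
\bbE\sum_{j>M}w_j^N\le C\sum_{j>M}\ell_j .
$$
Therefore the sums in \eqref{m} converge as well, and $m_\pm^N\to m_\pm$ in measure.

The Jacobi coefficients of a measure on $[0,1]$ are weakly continuous at every measure with infinite support. So $p_n^N\to p_n$ and $q_n^N\to q_n$ in measure, and by boundedness in $L^2$.

We have $\eta^N_k\to\eta_k$ for every $k$, and translations act strongly continuously on $L^2(\bbT)$. Hence $p_n^N(\al)=p_0^N(\al-n\eta^N)$ implies $p_n(\al)=p(\al-n\eta)$ with $p=p_0$. The same holds for $q$.

Choose trigonometric polynomials $T_k$ on $\bbT$ with $\sum\|p-T_k\|_2^2<\infty$. By the ergodic theorem, the mean square of the sequence $(p-T_k)(\al-n\eta)$ exists for a.e.\ $\al$, and its integral over $\bbT$ is $\|p-T_k\|_2^2$. So this mean square tends to zero a.e.\ as $k\to\infty$. The same argument applies to $q$.

(b) Along a subsequence, $J^N(\al)\to J(\al)$ strongly for a.e.\ $\al$. So the spectrum lies in $\bigcap\sE_N=\sE$. The exponential representation of the product \eqref{r} shows that $\arg r(\la+i0)=\pi/2$ a.e.\ on $\sE$. By (a), the same is true at every site, so $J(\al)$ is reflectionless.

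Suppose that an open interval $I$ meets $\sE$ but does not meet the spectrum. Then $r$ is real and strictly increasing on $I$, which forces $|\sE\cap I|=0$. Since $\sE$ is perfect, $I$ contains infinitely many gaps. Each of them contains a zero of $r$, a contradiction.

(c) By Lemma \ref{lmom}, $\bbE\,r^N=-2\pd_zG^N$. In the limit this identifies the mean of $\sigma_D$. The energy bound follows from \eqref{e2}, by lower semicontinuity and Fatou's lemma. By (a), the spectral measure of every site is then a.s.\ continuous.

(d) By \eqref{tail}, Lemma \ref{lpot} and Theorem \ref{t1}, we have $V^N\to V$ and $W^N\to W$ in measure. Also $u_1/u_0=-p_1r_+(z)$ converges in measure by the proof of (a), and $\operatorname{cap}\sE_N\to\operatorname{cap}\sE$. So the finite gap identities \eqref{weyl} pass to the limit for $n=1$. Iteration gives them for all $n$.
\end{proof}

\begin{remark}
Independence of the signs gives $\int e^{sW}d\al\le\exp(s^2\sum h_j^2/8)$. By the Borel--Cantelli lemma, $p_1\cdots p_n/(\operatorname{cap}\sE)^n=e^{O(\sqrt{\log n})}$ for a.e.\ $\al$.
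\end{remark}

\begin{proof}[Proof of Corollary \ref{ckdv}]
The image of $\mathsf S\cup\{\infty\}$ under $\la\mapsto\la/(\la+1)$ is a uniformly perfect set of the form \eqref{set}. By Theorem \ref{t1}, the finite gap trace formulas $U^N(\al)=\sum_{j\le N}(a_j+b_j-2\la_j^N(\al))$ converge to $U$ in $L^2(\bbT)$.

The finite gap solutions of KdV are $u^N=U^N(\al-x\xi^N-t\zeta^N)$, see \cite{DMN,EVY}. Here $\xi_k^N$ and $\zeta_k^N$ are fixed multiples of the first two coefficients in the expansion of $1-\om_k^N(\la)$, as $\la\to-\infty$, in odd powers of $(-\la)^{-1/2}$. By Lemma \ref{lpot}(c) they have limits $\xi_k$ and $\zeta_k$. So for fixed $(x,t)$ we have $u^N\to U(\al-x\xi-t\zeta)$ in $L^2(d\al)$.

All the gaps lie in $[0,1]$, so every derivative of $u^N$ is bounded uniformly in $N$ \cite{Lu}. Choose a subsequence that converges, for a.e.\ $\al$, at all rational points $(x,t)$. It then converges locally uniformly with all derivatives, and the limit solves KdV. Fubini's theorem identifies the limit a.e.\ in the plane and a.e.\ on both axes. The remaining claims are proved as in parts (a) and (b) above, with $1/(2\sqrt{-z})$ as the first factor in \eqref{r}.
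\end{proof}

\section{Widom condition and continuity}

Let $\Gamma\subset\cD(\sE)\times\bbT$ be the support of the distribution of $(D,\cA(D))$.

\begin{lemma}\label{lline}
If $\sum h_j=\infty$, then there is $e\in\bbR^{\mathbb N}$ with $e_1\ne0$ such that $(D,\al)\in\Gamma$ implies $(D,\al+se)\in\Gamma$ for all $s>0$.
\end{lemma}

\begin{proof}
Let $c_j\in(a_j,b_j)$ be the point where $G=h_j$. Define vectors $e^{(j)}$ by
$$
e^{(j)}_k=\frac{\om_k(c_j)-\om_k(a_j)}{h_j}\quad(k\ne j),\qquad e^{(j)}_j=0 .
$$
By Lemma \ref{lpot}(b), they lie in the compact set $\prod[-C_k,C_k]$, and $|e^{(j)}_1|$ is bounded below for $j\ne1$. Hence there is a point $e$, with $e_1\ne0$, such that $\sum\{h_j:e^{(j)}\in\mathcal O\}=\infty$ for every neighborhood $\mathcal O$ of $e$.

Fix $(D^0,\al^0)\in\Gamma$, $s>0$, $M$ and $\varepsilon>0$. Below, ``close'' refers to the first $M$ coordinates. Let $\cA_{[L]}$ be the part of \eqref{abel} with $j\le L$. It is continuous on $\cD(\sE)$.

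The series \eqref{abel} converges a.e. So there are $L\ge M$ and a divisor $D^1$, $\varepsilon$-close to $D^0$, such that $\cA_{[L]}(D^1)$ is $\varepsilon$-close to $\al^0$. Since $h_j\to0$, there is a finite set $\mathcal J$ of indices $j>L$ such that $\frac12\sum_{j\in\mathcal J}h_je^{(j)}$ is $\varepsilon$-close to $se$.

Take a large $L'>\max\mathcal J$. Let $D^2$ agree with $D^1$ for $j\le L$, let its coordinates be $(c_j,+1)$ for $j\in\mathcal J$, and put $\la_j=a_j$ for all other $j$. Then $\cA_{[L']}(D^2)$ is $2\varepsilon$-close to $\al^0+se$.

By Proposition \ref{pnu}, the first $L'$ coordinates of $D$ lie in any given neighborhood of those of $D^2$ with positive probability. The signs with $j>L'$ are independent of this event and of all the $\la_j$. So \eqref{tail} holds conditionally on this event. If $L'$ is large enough, $\cA(D)-\cA_{[L']}(D)$ is then $\varepsilon$-close to zero with conditional probability at least $1/2$. Thus every neighborhood of $(D^0,\al^0+se)$ has positive measure.
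\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Suppose that $p$ and $q$ are continuous, after a change on a null set. Then $r$ and $m_+=p_1^2r_+$ depend continuously on $\al$. Let $\al^{(n)}\to\al$, where the $\al^{(n)}$ belong to the set of full measure on which $J(\al^{(n)})=J(D(\al^{(n)}))$.

The product \eqref{r} is a continuous injective function of $\{\la_j\}$. So every $\la_j(\al^{(n)})$ converges. If the limit lies in the open gap, then $w_j$ has a positive limit. The measure of $m_+$ has the mass $(1+\ep_j)w_j/2$ in this gap, so $\ep_j$ converges as well. Hence $D(\al)$ extends to a continuous map on $\bbT$, and $\Gamma$ is its graph.

Lemma \ref{lline} now gives $D(\al+se)=D(\al)$ for all $\al$ and $s>0$. Applying $\cA$ for a.e.\ $\al$, we get $se=0$ in $\bbT$ for every $s>0$. This is impossible, since $e_1\ne0$.

Assume now that $1,\eta_1,\eta_2,\dots$ are rationally independent. Then the translation by $\eta$ is minimal and ergodic. Suppose that $J(\al)$ is Bohr almost periodic on a set of positive measure. Take $\al$ in this set such that the ergodic theorem holds at $\al$ for $p^2$ and for the products of $p$ with all characters.

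The Bohr--Fourier coefficient of $p(\al-n\eta)$ at the frequency $-m\cdot\eta$ is then $\hat p(m)e^{2\pi i\,m\cdot\al}$. By Parseval's identity there are no other frequencies. Hence this sequence equals $\tilde p(\al-n\eta)$ with a continuous function $\tilde p$ on $\bbT$, and $\tilde p$ has the same Fourier coefficients as $p$. The same applies to $q$. This contradicts the first part.
\end{proof}

\end{document}
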